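\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\diag}{diag}

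\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Factorizations without complex multiplication]{On Gross--Zagier factorizations\\ without complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a newform of weight one and a weakly holomorphic form of weight one we attach an explicit divisor in the field cut out by the adjoint Galois representation. It has the shape found by Gross and Zagier for singular moduli. After inverting an explicit set of small primes, we prove that these divisors are principal and that they present the adjoint part of the class group. Real dihedral and icosahedral newforms are included. As an application, we show unconditionally that the odd part of the minus class group of the narrow ring class field of discriminant $D>0$ can be computed in expected time polynomial in $D$.
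\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Differences of singular moduli have very small prime factors. Let $\tau_1,\tau_2$ be imaginary quadratic points of coprime fundamental discriminants $d_1,d_2$. By a theorem of Gross and Zagier \cite{GZ}, a prime dividing the norm of $j(\tau_1)-j(\tau_2)$ is at most $d_1d_2/4$ and splits in neither quadratic field, and its exponent is given by a finite formula. Schofer \cite{Schofer} extended this to norms of CM values of Borcherds products \cite{Bo98}. In his formula the exponent of an inert prime $p$ is a linear combination of the numbers
\begin{equation}\label{eq:shape}
 \tfrac12\,(\ord_p(n)+1)\,r(n/p),
\end{equation}
where $r$ counts ideals of given norm. The weights come from the principal part of a weakly holomorphic modular form. Duke and Li \cite{DL}, Ehlen \cite{Eh12,Eh17} and Viazovska \cite{Via} passed from the norm to the individual values. They showed that these are governed by binary theta series of weight one and the associated harmonic Maa\ss{} forms.

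A factorization of this kind says in particular that an ideal, written down from Fourier coefficients alone, is principal. The generator is supplied by complex multiplication, and it is natural to ask what remains when there is none. Duke and Li found numerical evidence for similar phenomena for an octahedral newform. Darmon and Vonk \cite{DV} conjectured factorizations of Gross--Zagier type for certain $p$-adic invariants of real quadratic fields. We show that, away from explicit small primes, the analogous ideals are principal for \emph{every} newform of weight one, and that there are no further relations among the primes involved.

\subsection{A theorem on real quadratic fields}\label{sec:intro-real}

Let $\rho:G_\Q\to\GL_2(\C)$ be the representation attached to a cuspidal newform of weight one, level $N$ and character $\eps=\det\rho$. We always assume that $N$ is minimal among the levels of its twists. Let $K$ be the field cut out by the projective representation, and put $G=\Gal(K/\Q)$. Fix a positive integer $m$ divisible by every prime factor of
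\[
 |G|\cdot N\cdot\prod_{p\mid N}(p^2-1).
\]
Choose a number field $E\subset\C$ that contains the eigenvalues of all $\rho(\sigma)$ and such that, in a suitable basis, $\rho$ takes values in $\GL_2(\calO_E)$. We put
\[
 R=\calO_E[1/m],\qquad M=N\prod_{p\mid N}p .
\]
For $n$ prime to $N$ let $a(n)$ be the $n$-th coefficient of the newform, and let $a(n)=0$ for all other $n\in\Q$.

We denote by $\calM$ the $R$-module of weakly holomorphic forms $f=\sum c_f(n)q^n$ of weight one for $\Gamma_0(M)$, with character $\eps^{-1}$ and coefficients in $R$, that are holomorphic at all cusps other than $\infty$.

Now let $F$ be a real quadratic field and suppose that $\rho=\Ind_F^\Q\chi$ for a ray class character $\chi$ of mixed signature. Write $\chi'$ for the conjugate of $\chi$, and use a basis in which $\rho|_{G_F}=\diag(\chi,\chi')$. Then $K$ is the cyclic extension of $F$ cut out by $\psi=\chi/\chi'$, and it is a CM field. Let $S$ be the set of primes $\frakp$ of $K$ lying over a prime $p\nmid N$ that is inert in $F$. For $\frakp\in S$ the matrix $\rho(\Frob_\frakp)$ is antidiagonal. Its upper right entry is a root of unity, which we call $u(\frakp)$.

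\begin{theorem}\label{thm:real}
Let $U\subset K^\times\otimes R$ be the submodule of elements on which $\Gal(K/F)$ acts by $\psi^{-1}$ and whose valuation vanishes at every prime outside $S$.
\begin{enumerate}
\item For every $f\in\calM$ there is a unique $\Psi(f)\in U$ such that
\[
 \ord_\frakp\Psi(f)=u(\frakp)\sum_{n>0}c_f(-n)\,\frac{\ord_p(n)+1}{2}\,a(n/p)
 \qquad\text{for all }\frakp\in S .
\]
\item Every element of $U$ is equal to $\Psi(f)$ for some $f\in\calM$.
\end{enumerate}
\end{theorem}

The formula should be compared with \eqref{eq:shape}. Of course, some multiple of any divisor is principal. The content of (1) is that no multiple is needed, although the class number of $K$ has not been inverted.

\subsection{Arbitrary newforms of weight one}

We return to a general $\rho$. Let $W$ be the $R$-module of $2\times2$ matrices of trace zero, with $G$ acting by conjugation through $\rho$. Write $\Div(K)$ for the group of fractional ideals of $K$. We consider
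\[
 \Div(\rho)=(\Div(K)\otimes W)^G,\qquad \Cl(\rho)=(\Cl(K)\otimes W)^G .
\]
An element of $\Div(\rho)$ is called \emph{principal} if it is the divisor of an element of $(K^\times\otimes W)^G$. Since $|G|\in R^\times$, this is equivalent to the vanishing of its class in $\Cl(\rho)$.

Put $g=\sum_{n>0}a(n)q^n$. For a prime $p\nmid N$ we define
\[
 g_p(\tau)=\sum_{k\ge1}a(p^{k-1})\,g(p^k\tau),\qquad
 Z_p=\sum_{\frakp\mid p}\frakp\otimes\Bigl(\rho(\Frob_\frakp)-\frac{a(p)}2\Bigr)\in\Div(\rho).
\]
The matrix $\rho(\Frob_\frakp)$ depends only on the prime $\frakp$ of $K$, because $\rho(G_K)$ consists of scalars. Writing $\CT$ for the constant term of a $q$-series, we attach to $f\in\calM$ the divisor
\[
 Z(f)=\sum_{p\nmid N}\CT(fg_p)\,Z_p .
\]
Only primes not exceeding the order of the pole of $f$ contribute. Finally, let
\[
 s=\bigl\lfloor[\SL_2(\Z):\Gamma_0(M)]/12\bigr\rfloor .
\]

\begin{theorem}\label{thm:main}
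For every $\rho$ as above, the following holds.
\begin{enumerate}
\item The divisor $Z(f)$ is principal for all $f\in\calM$.
\item Let $Z\in\Div(\rho)$ be principal and supported over primes $p\nmid N$ that do not split completely in $K$. Then $Z=Z(f)$ for some $f\in\calM$.
\item The classes of the $Z_p$ with $p\le s$ generate $\Cl(\rho)$.
\end{enumerate}
\end{theorem}

\subsection{Computing class groups}

Whether class groups can be computed in polynomial time is a basic open problem of algorithmic number theory, see \cite{Lenstra}. The general methods collect relations by testing random elements for smoothness. Under the generalized Riemann hypothesis and heuristic assumptions they run in subexponential time \cite{Buchmann,BF}. Polynomial time is attained by quantum algorithms \cite{BS}, and for suitable Galois groups the problem can be moved to subfields \cite{BFHP}. Bach's bound \cite{Bach} provides small generators under the generalized Riemann hypothesis. The recently announced zero-free half-planes for Hecke $L$-functions (see the account in \cite{Banks}) would do so unconditionally. Neither provides relations. Theorem \ref{thm:main} provides both.

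Let $D>0$ be a nonsquare discriminant such that the order of discriminant $D$ has no unit of norm $-1$. Let $h$ be its narrow class number. Its narrow ring class field $H_D$ is a CM field of degree $2h$. We write $\Cl(H_D)^-$ for the subgroup of the odd part of $\Cl(H_D)$ on which complex conjugation acts by $-1$, and we put
\[
 m_D=2hD\prod_{p\mid D}(p^2-1).
\]

\begin{theorem}\label{thm:alg}
\begin{enumerate}
\item There is a deterministic algorithm that, given $D$, computes the invariant factors of $\Cl(H_D)^-\otimes\Z[1/m_D]$ in time $D^{O(1)}$.
\item There is a probabilistic algorithm that, given $D$ and a multiplication table of the ring of integers of $H_D$, computes the invariant factors of $\Cl(H_D)^-$. Its output is always correct, and its expected running time is polynomial in $D$ and the length of the input.
\end{enumerate}
\end{theorem}

No unproved hypothesis is used. In any family with $h\ge D^\delta$ for a fixed $\delta>0$, the running time is polynomial in the size of the field. An example is $D=t^2-4$ with $t\ge4$, where $h=D^{1/2+o(1)}$ by Siegel's theorem. The order of $\Cl(H_D)^-$ is given by the analytic class number formula, but that formula does not determine the structure. To our knowledge, no classical polynomial time algorithm for the structure was known for these fields, even under the generalized Riemann hypothesis.

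\begin{remark}
Our results concern ideals. We do not give an analytic formula for $\Psi(f)$, and we prove neither the prediction of Duke and Li on coefficients of harmonic Maa\ss{} forms nor the conjecture of Darmon and Vonk. Theorems \ref{thm:real} and \ref{thm:main} say nothing at the primes dividing $m$. Theorem \ref{thm:alg} leaves out the $2$-part and the plus part of the class group.
\end{remark}

\subsection{The main ideas}

The series $g_p$ is the partial derivative of the Euler product of $g$ with respect to $a(p)$. By Serre duality, in the form used by Borcherds \cite{Bo99}, part (1) of Theorem \ref{thm:main} is equivalent to the statement that
\begin{equation}\label{eq:genseries}
 \sum_{p\nmid N}[Z_p]\,g_p\in\Cl(\rho)[[q]]
\end{equation}
is a cusp form of weight one with coefficients in the finite module $\Cl(\rho)$. Usually one deduces the modularity of such a series from the existence of Borcherds products. Here we prove the modularity first and read off the relations.

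By class field theory, $\Cl(\rho)$ parametrizes the first order deformations of $\rho$ with fixed determinant and no new ramification. We compute that the trace of $\Frob_p$ varies by exactly $[Z_p]$. Hence \eqref{eq:genseries} is the variation of $g$. It is modular by the theorem of Calegari and Geraghty \cite{CG}, which is the deep input of the proof. Conversely, any modular series of this shape is the variation of an eigenform. Its Galois representation is unramified at the residue characteristic \cite{CS}, so it comes from the class group. This gives part (2).

That class groups control deformations of dihedral representations is well known, see for instance \cite{CV}. Darmon, Lauder and Rotger \cite{DLR} computed the coefficients of $p$-adic first order deformations of real dihedral newforms by a similar trace calculation. For our purposes it is essential to stay in weight one, since this makes the bound $s$ independent of the residue characteristic. The class number may have prime factors that are exponentially large in the degree, and one matrix of polynomial size treats all of them at once.

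\section{Preliminaries}

We keep the notation of the introduction. The numbers $2$ and $\varphi(M)$ are units in $R$. So is the order of $\rho(G_\Q)$, because the order of its group of scalars divides $2\varphi(N)$. Hence the reduction of $\rho$ modulo any maximal ideal of $R$ is absolutely irreducible and has conductor $N$, minimal among its twists. In particular, $\rho(G_\Q)$ spans the matrix ring $M_2(R)$. We also recall that $N\ge23$.

We write $I_p$ for an inertia group at $p$, and $G_{\Q,N}$ for the Galois group of the maximal extension of $\Q$ unramified outside $N\infty$. By the minimality of $N$, the group $\rho(I_p)$ is not scalar for $p\mid N$.

\subsection{Cusp forms with coefficients in a module}

Let $L\in\{N,M\}$. We use the model of $X_1(L)$ over $R$ that classifies embeddings of $\mu_L$, so that $\infty$ is a section with parameter $q$. Let $\omega$ be the Hodge bundle. Following Katz \cite{Katz}, we put
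\[
 S_1(L;J)=H^0\bigl(X_1(L),\omega(-\mathrm{cusps})\otimes_RJ\bigr)
\]
for an $R$-module $J$. We let $S_1(L,\eps;J)$ be the direct summand on which the diamond operators act by $\eps$. A form $\Phi$ is determined by its expansion $\sum_{n>0}a_n(\Phi)q^n\in J[[q]]$.

The Hecke operators act on $S_1(L,\eps;J)$ by
\begin{equation}\label{eq:hecke}
 a_k(T_n\Phi)=\sum_{d\mid(k,n)}\eps(d)\,a_{kn/d^2}(\Phi),
\end{equation}
where $\eps(d)=0$ if $(d,N)>1$. This includes the case where $n$ is not invertible on $J$, see \cite[\S4]{Gross} and \cite[\S4.5]{Conrad}. For $p\mid N$ we write $U_p=T_p$. The operator $V_p:\Phi(q)\mapsto\Phi(q^p)$ multiplies the level by $p$.

\subsection{Principal parts}

Let $\calH$ be the quotient of $q^{-1}R[q^{-1}]$ by the principal parts $\sum_{n>0}c_f(-n)q^{-n}$ of all $f\in\calM$. The following is an integral version of the criterion in \cite[Theorem 3.1]{Bo99}.

\begin{lemma}\label{lem:duality}
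\begin{enumerate}
\item A series $\Phi\in qJ[[q]]$ belongs to $S_1(M,\eps;J)$ if and only if $\CT(f\Phi)=0$ for all $f\in\calM$. Thus $S_1(M,\eps;J)=\Hom_R(\calH,J)$.
\item The module $\calH$ is generated by $q^{-1},\dots,q^{-s}$. In particular, a form in $S_1(M,\eps;J)$ is determined by its first $s$ coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=X_1(M)$, and let $Y\subset X$ be the orbit of $\infty$ under the diamond operators. It consists of $\varphi(M)/2$ disjoint sections. Since $X\setminus Y$ is affine, $H^1(X,\omega)$ is the module of principal parts along $Y$ modulo those of the sections of $\omega$ over $X\setminus Y$. Taking $\eps^{-1}$-eigenspaces is exact. As $\eps(-1)=-1$, an eigenvector in the module of principal parts is freely determined by its component at $\infty$. By the $q$-expansion principle, the $\eps^{-1}$-eigenspace of $H^1(X,\omega)$ is therefore $\calH$.

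The Kodaira--Spencer isomorphism gives $\omega^{-1}\otimes\Omega^1_{X/R}\cong\omega(-\mathrm{cusps})$. Duality for the smooth proper curve $X/R$ then yields
\[
 \Hom_R(H^1(X,\omega),J)=S_1(M;J),
\]
where the pairing is the sum of the residues along $Y$. On the eigenspaces this sum is $\varphi(M)/2$ times the constant term at $\infty$. This proves (1).

Let $k$ be a residue field of $R$. A form in $S_1(M,\eps;k)$ whose first $s$ coefficients vanish has at least $(s+1)\varphi(M)/2$ zeros. This exceeds
\[
 \deg\omega=\varphi(M)\,[\SL_2(\Z):\Gamma_0(M)]/24,
\]
so the form is zero. As $\calH$ is finitely generated, (2) follows from (1) and Nakayama's lemma.
\end{proof}

\subsection{Galois representations}\label{sec:galois}

Let $\lambda$ be a maximal ideal of $R$, of residue characteristic $\ell$. Let $\calO$ be the completion of $R$ at $\lambda$, with field of fractions $E_\lambda$. We denote by $\T(L)$ the $\calO$-algebra of endomorphisms of $S_1(L;E_\lambda/\calO)$ generated by the $T_p$ and $\langle p\rangle$ with $p\nmid N\ell$. It also acts on $S_1(L;J)$ for each finite $\calO$-module $J$, since $J$ embeds in a power of $E_\lambda/\calO$. We need two results on this algebra.

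\begin{theorem}[{Calegari--Specter \cite{CS}}]\label{thm:CS}
There is a continuous two-dimensional pseudo-representation of $G_{\Q,N}$ with values in $\T(L)$ for which $\Frob_p$ has trace $T_p$ and determinant $\langle p\rangle$. This holds for all $p\nmid N$, including $p=\ell$. In particular $T_\ell\in\T(L)$.
\end{theorem}

\begin{theorem}[{Calegari--Geraghty \cite[Theorem 1.4]{CG}}]\label{thm:CG}
Let $\ell$ be odd. Let $\bar\rho:G_\Q\to\GL_2(\calO/\lambda)$ be odd, absolutely irreducible and unramified at $\ell$, with conductor $N$ minimal among its twists. Assume that no prime factor of $N$ is congruent to $\pm1$ modulo $\ell$. Then the universal minimal deformation ring of $\bar\rho$ is isomorphic to the localization of $\T(N)$ at the maximal ideal of $\bar\rho$. For $p\nmid N\ell$, the trace and determinant of $\Frob_p$ correspond to $T_p$ and $\langle p\rangle$.
\end{theorem}

In \cite{CG} the theorem is stated for a module $H^1(X_U,\omega\otimes\mathcal L_\sigma)$. Under our congruence condition, $X_U=X_1(N)$ and $\mathcal L_\sigma$ is trivial, so this module is dual to $S_1(N;E_\lambda/\calO)$. Since $\ell\nmid m$, the hypotheses hold for the reduction $\bar\rho$ of $\rho$. A deformation $\tilde\rho$ of $\bar\rho$ is minimal if its determinant is the Teichm\"uller lift $\eps$ and if $\tilde\rho(I_p)\to\bar\rho(I_p)$ is bijective for every prime $p$.

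\section{Class groups and first order deformations}

Let $J$ be a finite $R$-module. The trace form on $W$ is perfect and $|G|$ is invertible in $R$. Hence there is a bijection
\begin{equation}\label{eq:adjoint}
 \Hom_G(\Cl(K),W\otimes J)\longrightarrow\Hom_R(\Cl(\rho),J).
\end{equation}
It sends $\beta$ to the map $\sum\fraka_i\otimes w_i\mapsto|G|^{-1}\sum\tr(\beta(\fraka_i)w_i)$.

\begin{lemma}\label{lem:selmer}
Every class $\xi\in H^1(G_{\Q,N},W\otimes J)$ is trivial on all inertia groups. Restriction to $G_K$, the Artin map and \eqref{eq:adjoint} define a bijection
\[
 H^1(G_{\Q,N},W\otimes J)\longrightarrow\Hom_R(\Cl(\rho),J),\qquad \xi\mapsto\phi_\xi .
\]
\end{lemma}

\begin{proof}
We may assume that $J$ is killed by a power of a maximal ideal $\lambda$, of residue characteristic $\ell$. Let $p\mid N$. The group $I_p$ acts on $W$ through a quotient of order prime to $\ell$, and its maximal pro-$\ell$ quotient is $\Z_\ell(1)$. Therefore
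\[
 H^1(I_p,W\otimes J)=\Hom(\Z_\ell(1),W^{I_p}\otimes J).
\]
As $\rho(I_p)$ is not scalar, $W^{I_p}$ has rank at most one. Frobenius preserves the nondegenerate trace form on $W^{I_p}$, so it acts there by $\pm1$. It acts on $\Z_\ell(1)$ by $p$. Since $p^2-1\in R^\times$, the displayed group has no Frobenius invariants. This proves the first claim.

Because $|G|\in R^\times$, restriction identifies $H^1(G_\Q,W\otimes J)$ with $\Hom_G(G_K,W\otimes J)$. For the same reason, a class is trivial on $I_p$ if and only if it is trivial on $I_p\cap G_K$. The second claim now follows from class field theory.
\end{proof}

\begin{lemma}\label{lem:trace}
For every cocycle $\xi:G_{\Q,N}\to W\otimes J$ and every prime $p\nmid N$ we have
\[
 \phi_\xi([Z_p])=\tr\bigl(\xi(\Frob_p)\rho(\Frob_p)\bigr).
\]
The classes $[Z_p]$ generate $\Cl(\rho)$.
\end{lemma}

\begin{proof}
Let $\beta\in\Hom_G(\Cl(K),W\otimes J)$ correspond to $\xi$. Let $\frakp\mid p$ be a prime of $K$ of residue degree $d$, and let $\sigma\in G_{\Q,N}$ be a Frobenius element of $p$ at a place over $\frakp$. Then
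\[
 \beta(\frakp)=\xi(\sigma^d)=\sum_{i=0}^{d-1}\rho(\sigma)^i\xi(\sigma)\rho(\sigma)^{-i}.
\]
Since $\beta(\frakp)$ has trace zero, it follows that
\[
 \tr\Bigl(\beta(\frakp)\bigl(\rho(\sigma)-\tfrac12a(p)\bigr)\Bigr)=d\,\tr\bigl(\xi(\sigma)\rho(\sigma)\bigr).
\]
The left hand side is the same for the $|G|/d$ primes over $p$. Summing over them and dividing by $|G|$ gives the formula.

Suppose that $\phi_\xi$ kills all $[Z_p]$. By Chebotarev's theorem, $\tr(\xi(\sigma)\rho(\sigma))=0$ for all $\sigma$. If $\gamma$ fixes $K$, then $\xi(\gamma\sigma)=\xi(\gamma)+\xi(\sigma)$ and $\rho(\gamma)$ is an invertible scalar. Hence $\tr(\xi(\gamma)\rho(\sigma))=0$ for all $\sigma$. The $\rho(\sigma)$ span $M_2(R)$, so $\xi(\gamma)=0$, and thus $\phi_\xi=0$. Now apply this to the quotient map from $\Cl(\rho)$ to $J=\Cl(\rho)/\sum_pR[Z_p]$.
\end{proof}

\section{The relations in the class group}

\subsection{Modularity of the generating series}

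Let $J$ be a finite $R$-module, and let $x=(x_p)_{p\nmid N}$ be a family of elements of $J$. We put
\[
 \Phi_x=\sum_{p\nmid N}x_p\,g_p\in qJ[[q]].
\]
Regard $R\oplus J$ as a ring in which $J^2=0$. In $(R\oplus J)[[X]]$ we have
\[
 \frac1{1-(a(p)+x_p)X+\eps(p)X^2}
 =\frac{1+x_p\sum_{k\ge1}a(p^{k-1})X^k}{1-a(p)X+\eps(p)X^2}.
\]
Multiplying over all $p\nmid N$, we obtain the identity of formal Dirichlet series
\begin{equation}\label{eq:euler}
 \sum_{n>0}a_n(g+\Phi_x)\,n^{-z}
 =\prod_{p\nmid N}\bigl(1-(a(p)+x_p)p^{-z}+\eps(p)p^{-2z}\bigr)^{-1}.
\end{equation}

\begin{proposition}\label{prop:key}
The series $\Phi_x$ belongs to $S_1(M,\eps;J)$ if and only if there is a $\phi\in\Hom_R(\Cl(\rho),J)$ with $x_p=\phi([Z_p])$ for all $p\nmid N$.
\end{proposition}

\begin{proof}
We may assume that $\lambda^eJ=0$ for a maximal ideal $\lambda$ and some $e\ge1$. We use the notation of Section \ref{sec:galois} and the finite local ring $A=\calO/\lambda^e\oplus J$.

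Suppose first that $x_p=\phi([Z_p])$. Choose a cocycle $\xi$ with $\phi=\phi_\xi$. Then
\[
 \tilde\rho=(1+\xi)\rho:G_{\Q,N}\to\GL_2(A)
\]
is a representation with determinant $\eps$. By Lemma \ref{lem:selmer}, its restriction to each inertia group is conjugate to that of $\rho$. Thus it is a minimal deformation of $\bar\rho$. By Lemma \ref{lem:trace}, the trace of $\tilde\rho(\Frob_p)$ is $a(p)+x_p$. Theorem \ref{thm:CG} provides a homomorphism of $\calO$-algebras $\pi:\T(N)\to A$ with
\[
 \pi(T_p)=a(p)+x_p,\qquad \pi(\langle p\rangle)=\eps(p)
\]
for $p\nmid N\ell$. By Chebotarev's theorem, $\pi$ carries the pseudo-representation of Theorem \ref{thm:CS} to that of $\tilde\rho$. So these equations also hold for $p=\ell$. By \eqref{eq:euler}, the $J$-component $\delta$ of $\pi$ satisfies $\delta(T_n)=a_n(\Phi_x)$ for all $n$ prime to $N$.

The map $\pi$ factors through the direct factor of $\T(N)$ that acts faithfully on $S_1(N,\eps;E_\lambda/\calO)$. This factor is contained in the algebra $\T'$ generated by all $T_n$ on the same module. By the $q$-expansion principle, $(t,\Phi)\mapsto a_1(t\Phi)$ is a perfect duality between $\T'$ and $S_1(N,\eps;E_\lambda/\calO)$. Embed $J$ in a finite power $J'$ of $E_\lambda/\calO$. As $J'$ is injective, $\delta$ extends to an $\calO$-linear map $\T'\to J'$. Hence there is a form $\Phi\in S_1(N,\eps;J')$ with $a_n(\Phi)=a_n(\Phi_x)$ for all $n$ prime to $N$. Then
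\[
 \Phi_x=\prod_{p\mid N}(1-V_pU_p)\,\Phi\in S_1(M,\eps;J').
\]
By Lemma \ref{lem:duality} (1), it follows that $\Phi_x\in S_1(M,\eps;J)$.

Conversely, suppose that $\Phi_x\in S_1(M,\eps;J)$. By \eqref{eq:hecke} and \eqref{eq:euler}, the form $g+\Phi_x\in S_1(M,\eps;A)$ is a normalized eigenform. It defines a homomorphism $\T(M)\to A$. Theorem \ref{thm:CS} gives an $A$-valued pseudo-representation of $G_{\Q,N}$ with determinant $\eps$, and with trace $a(p)+x_p$ at $\Frob_p$ for all $p\nmid N$. Since $\bar\rho$ is absolutely irreducible, it comes from a representation $\tilde\rho:G_{\Q,N}\to\GL_2(A)$ by \cite{Nyssen}. By \cite{Carayol}, we may conjugate $\tilde\rho$ so that it agrees with $\rho$ over $A/J$. Then $\tilde\rho=(1+\xi)\rho$ for a cocycle $\xi$, which has trace zero because $\det\tilde\rho=\eps$. Lemma \ref{lem:trace} shows that $x_p=\phi_\xi([Z_p])$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

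Let $C$ be the $R$-module with generators $e_p$, for $p\nmid N$, and relations
\begin{equation}\label{eq:relations}
 \sum_{p\nmid N}\CT(fg_p)\,e_p=0\qquad(f\in\calM).
\end{equation}
Let $p>s$. By Lemma \ref{lem:duality} (2), there is an $f\in\calM$ whose principal part is $q^{-p}$ plus a combination of $q^{-1},\dots,q^{-s}$. The corresponding relation expresses $e_p$ through the $e_{p'}$ with $p'\le s$. So these finitely many elements generate $C$.

By Lemma \ref{lem:duality} (1), for every finite module $J$ we have
\[
 \Hom_R(C,J)=\{x\ :\ \Phi_x\in S_1(M,\eps;J)\}.
\]
Apply Proposition \ref{prop:key} to the identity map of $J=\Cl(\rho)$. It shows that $e_p\mapsto[Z_p]$ defines a homomorphism $C\to\Cl(\rho)$, which is assertion (1). This homomorphism is surjective by Lemma \ref{lem:trace}, and (3) follows. By the other half of Proposition \ref{prop:key}, every map from $C$ to a finite module factors through $\Cl(\rho)$. Finitely generated $R$-modules are residually finite, so
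\begin{equation}\label{eq:iso}
 C\cong\Cl(\rho).
\end{equation}

It remains to prove (2). Let $p\nmid N$ be a prime that does not split completely in $K$, and let $\frakp\mid p$. Taking the coefficient of $\frakp$ identifies the elements of $\Div(\rho)$ supported over $p$ with the invariants of $\Frob_\frakp$ in $W$. These form a direct summand of rank one. The quotient of the eigenvalues $\alpha,\alpha'$ of $\rho(\Frob_\frakp)$ is a root of unity different from $1$, of order dividing $|G|$. Hence
\[
 \det\bigl(\rho(\Frob_\frakp)-\tfrac12a(p)\bigr)=-(\alpha-\alpha')^2/4
\]
is a unit, and $Z_p$ generates the summand. A divisor $Z$ as in (2) can thus be written as $\sum n_pZ_p$ with $n_p\in R$. By \eqref{eq:iso}, the element $\sum n_pe_p$ is the left hand side of \eqref{eq:relations} for some $f\in\calM$. Then $Z=Z(f)$. \qed

\subsection{A finite presentation}

For computations we need a bound on the relations as well. Stability under Hecke operators is also the basis of Schaeffer's method \cite{Schaeffer} for computing forms of weight one.

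\begin{proposition}\label{prop:finite}
The module $\Cl(\rho)$ is presented by the generators $e_p$ with $p\le s^2$ and the relations \eqref{eq:relations} for the $f\in\calM$ with a pole of order at most $s^2$.
\end{proposition}

\begin{proof}
Let $C'$ be the module so presented. It surjects onto $C$. It suffices to show that every map from $C'$ to a finite module $J$ factors through $C$. Let such a map be given by $e_p\mapsto x_p$, and put $x_p=0$ for $p>s^2$. The first $s^2$ coefficients of $\Phi_x$ define a linear map on the span of $q^{-1},\dots,q^{-s^2}$, which kills all principal parts of forms in $\calM$ lying in this span. By Lemma \ref{lem:duality}, there is a $\Phi\in S_1(M,\eps;J)$ with the same first $s^2$ coefficients as $\Phi_x$.

Write $\tilde g=g+\Phi=\sum b_nq^n$, a form with coefficients in $R\oplus J$. For $k,n\le s$, equations \eqref{eq:hecke} and \eqref{eq:euler} give $a_k(T_n\tilde g)=b_kb_n$. So $T_n\tilde g=b_n\tilde g$ for $n\le s$, by Lemma \ref{lem:duality} (2). For arbitrary $n$ and $k\le s$, the symmetry of \eqref{eq:hecke} now yields
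\[
 a_k(T_n\tilde g)=a_n(T_k\tilde g)=b_kb_n .
\]
Hence $\tilde g$ is an eigenform of all $T_n$. The primes $p\mid N$ are at most $s$, since $N\ge12$, and so $b_p=0$ for these. By \eqref{eq:euler} we obtain $\Phi=\Phi_{x'}$ with $x'_p=a_p(\Phi)$. The family $x'$ defines the required map $C\to J$.
\end{proof}

\section{The real quadratic situation}

\subsection{Proof of Theorem \ref{thm:real}}\label{sec:real}

Let $\rho=\Ind_F^\Q\chi$ be as in Section \ref{sec:intro-real}. We have $W=W_0\oplus W_1$, where $W_0$ consists of the diagonal and $W_1$ of the antidiagonal matrices. The divisor $Z_p$ has coefficients in $W_0$ if $p$ splits in $F$, and in $W_1$ if $p$ is inert. Moreover, $W_1\cong\Ind_F^\Q\psi$. Therefore, for any $G$-module $B$, taking the upper right entry identifies $(B\otimes W_1)^G$ with the $\psi^{-1}$-eigenspace of $\Gal(K/F)$ in $B\otimes R$. For inert $p$ this sends $Z_p$ to $\sum_{\frakp\mid p}u(\frakp)\frakp$.

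If $p$ is inert, then $a(p^{2i+1})=0$ and $a(p^{2i})=(-\eps(p))^i$. It follows that
\[
 g_p=\sum_{n>0}\frac{\ord_p(n)+1}{2}\,a(n/p)\,q^n .
\]
So the divisor prescribed in Theorem \ref{thm:real} is the $W_1$-component of $Z(f)$, and $\Psi(f)$ exists by Theorem \ref{thm:main} (1).

Complex conjugation acts on $U$ by $-1$. Since $K$ is a CM field, the $(-1)$-eigenspace in $\calO_K^\times\otimes R$ is generated by roots of unity. It vanishes, because the prime factors of their number divide $2N$. Thus an element of $U$ is determined by its divisor. This gives the uniqueness, and part (2) follows from Theorem \ref{thm:main} (2). \qed

\subsection{The primes not dividing $m_D$}

From now on $D$ is as in Theorem \ref{thm:alg}, and we write $F=\Q(\sqrt D)$ and $H=H_D$. A character of $\Gal(H/F)$ is called \emph{odd} if it is nontrivial on complex conjugation.

\begin{lemma}\label{lem:lift}
Every odd character $\psi$ is of the form $\chi/\chi'$, where $\chi$ has mixed signature and the conductor $N$ of $\Ind_F^\Q\chi$ is minimal among its twists. We have $N\mid4D^3$, and every prime factor of $N$ divides $D$.
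\end{lemma}

\begin{proof}
The field cut out by $\psi$ is dihedral over $\Q$. So $\diag(\psi,1)$ extends to a representation $G_\Q\to\PGL_2(\C)$ that is antidiagonal outside $G_F$. Every lift to $\GL_2(\C)$ is induced from a character $\chi$ with $\chi/\chi'=\psi$, and $\chi$ has mixed signature because $\psi$ is odd. By Tate's theorem \cite[\S6]{Serre}, given local lifts that are unramified at almost all primes, there is a global lift agreeing with them on all inertia groups.

For $p\nmid D$ we take an unramified lift, and for split $p\mid D$ we take $\diag(\psi,1)$. Let $p\mid D$ be nonsplit. The local component $\psi_p$ is trivial on $\Q_p^\times$ and on the units congruent to $1$ modulo $D$. So $\chi_p(y/y')=\psi_p(y)$ defines a character of the group of elements of norm one. If $v$ has norm one and $v\equiv1\bmod 2D$, then $v=y/y'$ with $y=(1+v)/2\equiv1\bmod D$. Hence $\chi_p$ extends to a character of finite order of $F_p^\times$ with conductor dividing $2D$. We take the representation induced from it.

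The resulting global lift is unramified outside $D$ and has conductor dividing $4D^3$. Twists can be chosen independently on each inertia group, so the minimal conductor of a twist divides this one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg} (1)]
In this proof, ``polynomial'' means $D^{O(1)}$. The ray class group of $F$ modulo $4D^3$ and the two real places has polynomial order. It can be tabulated, together with its characters, in polynomial time by the reduction theory of binary quadratic forms. For one odd $\psi$ in each Galois orbit, we select a $\chi$ with $\chi/\chi'=\psi$ whose conductor has least norm. By Lemma \ref{lem:lift}, our results apply to $\rho=\Ind_F^\Q\chi$ with $m=m_D$, and with $E$ the cyclotomic field generated by the square roots of the values of $\chi$. The numbers $M$, $s$ and $[E:\Q]$ are polynomial.

To compute the relations, consider
\[
 \Delta_M(\tau)=\prod_{d\mid M}\Delta(d\tau)^{\mu(M/d)d},
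\]
where $\Delta$ is the discriminant function. It has weight $12\varphi(M)$, integral coefficients, leading coefficient $1$, and no zeros or poles in the upper half-plane. Its order at a cusp of denominator $c\mid M$ is a multiple of $\sum_{d\mid M}\mu(M/d)(c,d)^2$, which vanishes for $c\ne M$. Its order at $\infty$ is $\varphi(M)[\SL_2(\Z):\Gamma_0(M)]\ge s$. So the forms in Proposition \ref{prop:finite} are the quotients by $\Delta_M^s$ of those holomorphic forms of weight $1+12s\varphi(M)$ and character $\eps^{-1}$, with coefficients in $R$, that vanish to the appropriate order at $\infty$.

Modular symbols and Eisenstein series give an $E$-basis of this space, to any polynomial precision, in polynomial time \cite{Stein}. By \cite{Sturm}, integrality can be tested on polynomially many coefficients. Hermite and Smith normal forms over $\Z$ are computable in polynomial time \cite{KB}. We thus find the lattice of forms with coefficients in $\calO_E$, and with it the presentation of Proposition \ref{prop:finite}.

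Now add the relations $e_p=0$ for the primes $p$ that split in $F$. By Section \ref{sec:real}, the result is the $\psi^{-1}$-eigenspace in $\Cl(K)\otimes R$. As $[H:K]\in R^\times$, this is also the $\psi^{-1}$-eigenspace in $\Cl(H)\otimes R$. We compute its invariant factors as an abelian group. It is the sum of $[E:\Q(\psi)]$ copies of the component of $\Cl(H)\otimes\Z[1/m_D]$ belonging to the Galois orbit of $\psi$. The sum of these components over all odd orbits is $\Cl(H)^-\otimes\Z[1/m_D]$.
\end{proof}

\subsection{The remaining odd primes}

The prime factors of $m_D$ are polynomial in $D$. For such primes no modular forms are needed. We combine the algorithm of Lenstra and Silverberg \cite{LS} with power residue symbols, used as in the number field sieve \cite{BLP}. The following proposition completes the proof of Theorem \ref{thm:alg}.

\begin{proposition}
Given $D$, the ring $\calO_H$ and an odd prime $\ell$, the invariant factors of $\Cl(H)^-\otimes\Z_\ell$ can be computed, without error, in expected time polynomial in $D$, $\ell$ and the length of the input.
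\end{proposition}

\begin{proof}
\emph{The order.} Let $\mu_H$ be the group of roots of unity in $H$. Up to a factor $1$ or $2$, the relative class number $h^-$ of $H$ is $|\mu_H|\prod_{\psi\text{ odd}}\frac14L(0,\psi)$. The values $L(0,\psi)$ are computed in polynomial time by Shintani's formula \cite{Shintani}.

\emph{The group law.} Consider the pairs $(\fraka,t)$ in which $\fraka$ is a fractional ideal of $H$ and $t$ is a totally positive element of the maximal real subfield, with $\fraka\bar\fraka=(t)$. Let $\calP$ be the group of these pairs modulo the pairs $((v),v\bar v)$. The kernel of $\calP\to\Cl(H)$ is killed by $2$. The image lies in the kernel of the norm to the maximal real subfield and contains all classes $\fraka/\bar\fraka$. So $2h^-$ kills $\calP$, and the $\ell$-Sylow subgroup $P$ of $\calP$ is isomorphic to $\Cl(H)^-\otimes\Z_\ell$.

By the main result of \cite{LS}, one can decide in deterministic polynomial time whether a given pair is of the form $((v),v\bar v)$, and find $v$ if it is. Representatives can be kept small as follows. The form $\tr_{H/\Q}(y\bar y/t)$ on $\fraka$ has the absolute discriminant of $H$ as its determinant. Lattice reduction finds a short $y\in\fraka$, and we pass to $(y^{-1}\fraka,t/y\bar y)$. This pair has polynomial size, since $y\fraka^{-1}$ is an integral ideal dividing the totally positive integer $y\bar y/t$, whose trace is at most $\exp(D^{O(1)})$. We can therefore compute products and powers in $\calP$, and orders in $P$, in polynomial time.

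\emph{Random primes.} Put $H'=H(\zeta_\ell)$. Let $H''/H'$ be any cyclic extension of degree $\ell$ that is unramified outside $\ell$. Its degree and root discriminant are $(D\ell)^{O(1)}$. We apply Stark's theorem \cite[Theorem 3]{Stark} to $H''/H'$, which has odd degree, and then to the Galois extension $H'/\Q$. It shows that an exceptional zero of $\zeta_{H''}$ or $\zeta_{H'}$ belongs to a quadratic subfield of $H'$. Its distance from $1$ is therefore at least $(D\ell)^{-O(1)}$.

Call a prime $\frakr$ of $H$ a \emph{sample} if it lies over a rational prime $r\le Y$ that splits completely in $H'$. By the unconditional effective Chebotarev theorem \cite[Theorem 1.3]{LO}, we can choose $Y=\exp((D\ell)^{O(1)})$ with the following two properties. First, such primes $r$ make up a proportion at least $(D\ell)^{-O(1)}$ of the integers up to $Y$, so that a uniformly random sample can be drawn in expected polynomial time. Second, for every $H''$ as above, the primes of $H'$ over a random sample are inert in $H''$ with probability at least $1/2$. This remains true if we discard the samples over the $(D\ell)^{O(1)}$ rational primes at which the elements $v_i$ below are not units.

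\emph{Relations in $P[\ell]$.} Let $y_1,\dots,y_k\in P[\ell]$ be represented by small pairs $(\fraka_i,t_i)$. Compute $v_i$ with $\fraka_i^\ell=(v_i)$ and $t_i^\ell=v_i\bar v_i$, and let $v_0$ generate $\mu_H$. Such a $v_i$ is unique up to $\mu_H$. It follows that $\prod_{i\ge1}y_i^{n_i}=1$ if and only if $\prod_{i\ge0}v_i^{n_i}$ is an $\ell$-th power in $H$ for some $n_0$.

The vectors in $\F_\ell^{k+1}$ that give $\ell$-th powers lie in the kernel of the $\ell$-th power residue symbol at every sample. If a product of the $v_i$ is not an $\ell$-th power in $H$, then its $\ell$-th root generates a field $H''$ as above. So, as long as the common kernel of the symbols drawn so far is too large, a new sample reduces it with probability at least $1/2$. After each sample we test whether a basis of the common kernel consists of true relations among the $y_i$. When it does, we have found all relations.

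\emph{A basis of $P$.} Let $y_1,\dots,y_k$ be nontrivial elements of $P$, of orders $\ell^{e_1},\dots,\ell^{e_k}$. If the elements $y_i^{\ell^{e_i-1}}$ are independent, then the $y_i$ form a basis of the group they generate. Otherwise take a nontrivial relation with exponents $0\le n_i<\ell$, and choose $j$ with $n_j\ne0$ and $e_j$ minimal. Replace $y_j$ by
\[
 \prod_{n_i\ne0}y_i^{\,n_i\ell^{e_i-e_j}},
\]
and omit it if it is trivial. This preserves the subgroup and lowers $\sum e_i$. So we reach a basis after polynomially many steps.

Finally, raising $(\fraka/\bar\fraka,1)$ to the prime-to-$\ell$ part of a known multiple of $2h^-$ defines a surjection $\Cl(H)\to P$. A subgroup of index $\ell$ in $\Cl(H)$ determines a field $H''$. So the image of a random sample lies outside any given proper subgroup of $P$ with probability at least $1/2$. We adjoin such images, updating the basis, until the order of the subgroup equals the $\ell$-part of $h^-$. The expected number of rounds is $O(\log|P|)$, which is polynomial.
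\end{proof}

\begin{thebibliography}{99}

\bibitem{Bach} E. Bach, \emph{Explicit bounds for primality testing and related problems}, Math. Comp. 55 (1990).

\bibitem{Banks} W. D. Banks, \emph{Landau--Siegel zeros over a base field and effective Brauer--Siegel}, arXiv:2610.31402.

\bibitem{BF} J.-F. Biasse and C. Fieker, \emph{Subexponential class group and unit group computation in large degree number fields}, LMS J. Comput. Math. 17 (2014).

\bibitem{BFHP} J.-F. Biasse, C. Fieker, T. Hofmann and A. Page, \emph{Norm relations and computational problems in number fields}, J. Lond. Math. Soc. 105 (2022).

\bibitem{BS} J.-F. Biasse and F. Song, \emph{Efficient quantum algorithms for computing class groups and solving the principal ideal problem in arbitrary degree number fields}, Proceedings of SODA 2016.

\bibitem{Bo98} R. E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

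\bibitem{Bo99} R. E. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem{Buchmann} J. Buchmann, \emph{A subexponential algorithm for the determination of class groups and regulators of algebraic number fields}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.

\bibitem{BLP} J. P. Buhler, H. W. Lenstra, Jr. and C. Pomerance, \emph{Factoring integers with the number field sieve}, Lecture Notes in Math. 1554, Springer, 1993.

\bibitem{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{CS} F. Calegari and J. Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory 13 (2019).

\bibitem{Carayol} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).

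\bibitem{CV} S. Cho and V. Vatsal, \emph{Deformations of induced Galois representations}, J. Reine Angew. Math. 556 (2003).

\bibitem{Conrad} B. Conrad, \emph{Arithmetic moduli of generalized elliptic curves}, J. Inst. Math. Jussieu 6 (2007).

\bibitem{DLR} H. Darmon, A. Lauder and V. Rotger, \emph{Overconvergent generalised eigenforms of weight one and class fields of real quadratic fields}, Adv. Math. 283 (2015).

\bibitem{DV} H. Darmon and J. Vonk, \emph{Singular moduli for real quadratic fields: a rigid analytic approach}, Duke Math. J. 170 (2021).

\bibitem{DL} W. Duke and Y. Li, \emph{Harmonic Maass forms of weight $1$}, Duke Math. J. 164 (2015).

\bibitem{Eh12} S. Ehlen, \emph{On CM values of Borcherds products and harmonic weak Maa\ss{} forms of weight one}, arXiv preprint, 2012.

\bibitem{Eh17} S. Ehlen, \emph{CM values of regularized theta lifts and harmonic weak Maa\ss{} forms of weight $1$}, Duke Math. J. 166 (2017).

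\bibitem{Gross} B. H. Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. 61 (1990).

\bibitem{GZ} B. H. Gross and D. B. Zagier, \emph{On singular moduli}, J. Reine Angew. Math. 355 (1985).

\bibitem{KB} R. Kannan and A. Bachem, \emph{Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix}, SIAM J. Comput. 8 (1979).

\bibitem{Katz} N. M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, Algebraic Number Fields (Durham, 1975), Academic Press, 1977.

\bibitem{Lenstra} H. W. Lenstra, Jr., \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. 26 (1992).

\bibitem{LS} H. W. Lenstra, Jr. and A. Silverberg, \emph{Testing isomorphism of lattices over CM-orders}, SIAM J. Comput. 48 (2019).

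\bibitem{Nyssen} L. Nyssen, \emph{Pseudo-repr\'esentations}, Math. Ann. 306 (1996).

\bibitem{Schaeffer} G. J. Schaeffer, \emph{Hecke stability and weight $1$ modular forms}, Math. Z. 281 (2015).

\bibitem{Schofer} J. Schofer, \emph{Borcherds forms and generalizations of singular moduli}, J. Reine Angew. Math. 629 (2009).

\bibitem{Serre} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, Algebraic Number Fields (Durham, 1975), Academic Press, 1977.

\bibitem{Shintani} T. Shintani, \emph{On evaluation of zeta functions of totally real algebraic number fields at non-positive integers}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976).

\bibitem{Stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).

\bibitem{Stein} W. Stein, \emph{Modular forms, a computational approach}, Graduate Studies in Mathematics 79, Amer. Math. Soc., 2007.

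\bibitem{Sturm} J. Sturm, \emph{On the congruence of modular forms}, Lecture Notes in Math. 1240, Springer, 1987.

\bibitem{Via} M. Viazovska, \emph{Petersson inner products of weight-one modular forms}, J. Reine Angew. Math. 749 (2019).

\end{thebibliography}

\end{document}
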